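# Subexponential growth characterizes $L^p$-independence of spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Uniformly subexponential volume growth is the standard sufficient condition for the $L^p$-spectra of Laplace and Schrödinger operators to be independent of $p$. We prove the converse. Let $\Gamma$ be a finitely generated group of exponential growth and let $p\ne2$. Then some real symmetric finitely supported convolution operator on $\Gamma$ has non-real $\ell^p$-spectrum. So does the Laplacian of some $\Gamma$-periodic metric graph. So does, on any $\Gamma$-cover of a closed manifold of dimension at least three, the Laplacian of some metric in each conformal class. In particular, the quasi-Hermitian discrete groups are exactly those of locally subexponential growth. We also give a spectral formula for the growth rate, and a converse for all spaces of bounded geometry.

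## 1. Introduction

We consider operators $H=-\Delta+V$, with $V$ real and bounded, on complete manifolds and on metric graphs with Kirchhoff conditions. We also consider real symmetric finitely supported convolution operators on groups. Write $\sigma_p(H)$ for the spectrum on $L^p$. For $p<\infty$ the realization is defined by the semigroup $e^{-tH}$, and for $p=\infty$ by duality. Thus $\sigma_p=\sigma_{p'}$ for conjugate exponents.

A space of bounded geometry has *uniformly subexponential growth* if $\frac1r\log\sup_x|B(x,r)|\to0$.

### Previous results

**Sufficiency.** Hempel and Voigt [HV] proved that $\sigma_p=\sigma_2$ on $\mathbb R^d$. The same holds under uniformly subexponential growth. This is due to Sturm [St] for manifolds, to Bauer, Hua and Keller [BHK] for discrete graphs, and to Becker, Gregorio and Mugnolo [BGM] for metric graphs. See [KV] for an abstract version, and [Hu, P1] for groups.

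**Necessity.** To my knowledge, the best results were the following.

- Sturm [St] proved dependence on $p$ when the volume grows exponentially, uniformly and in every direction. For a normal cover of a closed manifold, Brooks' theorem [Br] gives $\sigma_1(\Delta)\neq\sigma_2(\Delta)$ when the deck group is non-amenable.
- A discrete group $\Gamma$ is *quasi-Hermitian* if every finitely supported $f=f^*$ has real spectrum in $\ell^1(\Gamma)$. Extending work of Jenkins [J] and Palma [P2], Samei and Wiersma [SW] proved that such groups are amenable and contain no free subsemigroup of rank two. They deduced subexponential growth in the elementary amenable case. They asked for an analogue for the $\ell^p$-convolution algebras $\mathrm{PF}^*_p$, and obtained one for rapid decay and Kunze–Stein groups.
- Omland [O] recently proved that, for finitely generated $\Gamma$, *all* self-adjoint elements of $\ell^1(\Gamma)$ have real spectrum exactly when $\Gamma$ is virtually nilpotent. His counterexamples are infinite sums, and they exist even on groups of intermediate growth. They do not decide the question for finitely supported or differential operators.

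### New results

**Theorem A.** *Let $\Gamma$ be a finitely generated group and let $p\in[1,\infty]$, $p\neq2$. Let $X\to M$ be any connected normal cover, with deck group $\Gamma$, of a closed Riemannian manifold $(M,\mathsf g)$ of dimension $d\ge3$. The following are equivalent.*

- **(a)** *$\Gamma$ has subexponential growth.*
- **(b)** *Every real symmetric finitely supported convolution operator has real spectrum on $\ell^p(\Gamma)$.*
- **(c)** *On every connected metric graph with a free cocompact isometric $\Gamma$-action, the Kirchhoff Laplacian has real $L^p$-spectrum.*
- **(d)** *For every real $V\in C^\infty(M)$, the operator $-\Delta_{\mathsf g}+V$ has real spectrum on $L^p(X)$.*
- **(e)** *For every smooth metric $\mathsf g'$ on $M$ conformal to $\mathsf g$, the operator $\Delta_{\mathsf g'}$ has real spectrum on $L^p(X)$.*

*In (b)–(e), "real spectrum" may be replaced by "$\sigma_p=\sigma_2$".*

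By Brooks' theorem, the bottom of the spectrum detects amenability. Theorem A says that the whole spectrum detects growth.

**Corollary.** *A discrete group is quasi-Hermitian if and only if all its finitely generated subgroups have subexponential growth. The same holds with $\ell^1$ replaced by $\mathrm{PF}_p^*$, for any $p\ne2$.*

The "if" part is known [SW, §4]. The converse follows from (b): an element supported in a subgroup acts separately on each coset, and its spectrum in either algebra contains its operator spectrum. This answers the question of [SW] for all discrete groups.

Fix a word length on $\Gamma$, with balls $B_n$ and growth rate $h=\lim\frac1n\log|B_n|$. Let $r_p(f)$ be the spectral radius of $f\in\mathbb C\Gamma$ on $\ell^p$, and $\|f\|$ its operator norm on $\ell^2$.

**Theorem B.** *For every finitely generated group and every $p\in[1,\infty]$,*
$$\lim_{n\to\infty}\frac1n\log\ \sup_{f\ne0,\ \operatorname{supp}f\subset B_n}\frac{r_p(f)}{\|f\|}=h\left|\frac1p-\frac12\right|.$$

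**Theorem C.** *Let $X$ be a connected Riemannian manifold of bounded geometry, or a connected metric graph with bounded degrees and with edge lengths bounded above and below. Let $p\ne2$. Then $\sigma_p(-\Delta+V)$ is real for all real $V\in L^\infty(X)$ if and only if $X$ has uniformly subexponential growth.*

The growth hypothesis of [BGM] is stated for balls around one vertex. Theorem C shows that it must be read uniformly. For example, a half-line with a binary tree of depth $j$ attached at each point $2^j$ has linear growth from the origin, but does not have uniformly subexponential growth.

### Method

The difficulty is cancellation in high powers of a signed element of an unknown group. We make the coefficients nonzero integer polynomials in a parameter. By Jensen's formula, these cannot be small on average. For manifolds we need a version that survives approximation, although spectra can collapse under small perturbations. This is Proposition 4.1.

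Our use of subharmonicity is in the spirit of Herman [Her] and of the capacity arguments in [FRW, P2]. Lemma 3.1 is a construction of Rudin–Shapiro type. Simulating graphs by differential operators follows ideas of von Below [Be] and Colin de Verdière [CdV].

## 2. Preliminaries

If $F$ is holomorphic with values in a Banach space, then $\log\|F\|$ is subharmonic. Suppose the functions $u_k$ are subharmonic near the closure of a disc, half-disc or annulus $\Omega$, and are uniformly bounded above on $\partial\Omega$. With $\omega_\zeta$ denoting harmonic measure, Fatou's lemma gives
$$\limsup_k u_k(\zeta)\le\int_{\partial\Omega}\limsup_k u_k\,d\omega_\zeta\qquad(\zeta\in\Omega).\tag{2.1}$$

For $1<q<2$, call $H$ **$q$-singular** if there are $\lambda\in\mathbb R\setminus\sigma_2(H)$ and $\varphi\in L^1\cap L^2$ with $(H-\lambda)^{-1}\varphi\notin L^q$.

**Lemma 2.1.** *If $H$ is $q$-singular, then $\sigma_p(H)\not\subset\mathbb R$ for every $p\notin[q,q']$.*

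*Proof.* By duality we may take $p<q$. Suppose $\sigma_p(H)\subset\mathbb R$. The $L^p$ and $L^2$ resolvents agree on $\varphi$ in a left half-plane. By analytic continuation they agree at every non-real $z$.

Let $u=(H-\lambda)^{-1}\varphi$ and $\Omega_k=\{2^{-k}<|u|\le2^{1-k}\}$ for $k\ge1$, so that $|\Omega_k|\le C4^k$. Using the $L^2$ resolvent, put
$$u_k(z)=\tfrac1k\log\|(H-z)^{-1}\varphi\|_{L^p(\Omega_k)}.$$
By Hölder's inequality these functions are uniformly bounded above near $\lambda$. Their upper limit is at most $0$ off the real axis. By (2.1), $\|u\|_{L^p(\Omega_k)}\le e^{o(k)}$. Hence $\int_{\Omega_k}|u|^q\le2^{(1-k)(q-p)}e^{o(k)}$, which is summable. Since $|u|^q\le|u|^2$ where $|u|>1$, we get $u\in L^q$, a contradiction. ∎

We recall why uniformly subexponential growth gives $\sigma_p=\sigma_2$. For $z\notin\sigma_2(H)$,
$$(H-z)^{-1}=\int_0^2e^{-t(H-z)}dt+e^{2z}e^{-H}(H-z)^{-1}e^{-H}.$$
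The first term is bounded on every $L^p$. By the Combes–Thomas estimate and heat kernel bounds, the second has kernel $O(e^{-\epsilon\operatorname{dist}(x,y)})$. Schur's test gives $\sigma_p\subset\sigma_2$, and duality and interpolation give equality.

For Theorems A and C it therefore remains to construct $q$-singular operators, for each $q\in(1,2)$, when the growth condition fails.

**Notation.** Let $I$ be finite. A *periodic matrix* on $\Gamma\times I$ has the form $T((\gamma,i),(\gamma',j))=T_{ij}(\gamma^{-1}\gamma')$. Its $\ell^2$ operator norm $\|T\|$ is dominated, for $\kappa\ge0$, by the submultiplicative norm
$$[T]_\kappa=\sum_{i,j,\gamma}|T_{ij}(\gamma)|e^{\kappa|\gamma|}.$$
Let $\mathcal A_\kappa$ be the resulting Banach algebra. When $I$ is a point, this is the regular representation of $\mathbb C\Gamma$, with transpose $f^{\mathsf T}(g)=f(g^{-1})$. We write $\|f\|_{\ell^p}$ for the norm of the coefficient sequence. Submultiplicativity gives $|B_n|\ge e^{hn}$. Integrals over the unit circle $\mathbb T$ are normalized.

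## 3. Proof of Theorem B

**Lemma 3.1.** *Let $\delta>0$. For all large $n$ there is a family $F_\zeta=\sum_{g\in B_n}F_\zeta(g)\,g$ such that every $F_\zeta(g)$, $g\in B_n$, is a nonzero polynomial in $\zeta$ with nonnegative integer coefficients, and*
$$\int_{\mathbb T}\log^+\|F_\zeta\|\le n(h/2+\delta).$$

*Proof.* Write $B_r=\{g_1,\dots,g_N\}$ and $\Phi_\zeta=(\zeta^{ij})_{i,j=1}^N$. On $\mathbb T$, the $(i,i')$ entry of $\Phi_\zeta\Phi_\zeta^*$ is $\mathsf D(\zeta^{i-i'})$, where $\mathsf D(\zeta)=\zeta+\dots+\zeta^N$. Bounding the row sums gives
$$\|\Phi_\zeta\|^2\le N+2\sum_{l=1}^{N-1}|\mathsf D(\zeta^l)|.$$
Since $|\mathsf D(e^{2\pi ix})|\le\min(N,1/|2x|)$ for $|x|\le\frac12$, we have $\int_{\mathbb T}|\mathsf D|\le1+\log N$. By concavity of the logarithm, we can fix $r$ so large that
$$\int_{\mathbb T}\log\|\Phi_\zeta\|\le\tfrac12\log\big(N(3+2\log N)\big)\le r(h+\delta)/2 .$$

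For $n=mr+s$ with $0\le s<r$, set
$$F_\zeta=\Big(\sum_{i_1,\dots,i_m=1}^N\zeta^{i_1i_2+i_2i_3+\dots+i_{m-1}i_m}\,g_{i_1}\cdots g_{i_m}\Big)\Big(\sum_{g\in B_s}g\Big).$$
The coefficients are as required, because $B_r^mB_s=B_n$. The first factor is the sum of all entries of $U(\Phi_\zeta U)^{m-1}$, where $U=\operatorname{diag}(g_1,\dots,g_N)$ is unitary on $\ell^2(\Gamma)^N$. Hence $\|F_\zeta\|\le N^2\|\Phi_\zeta\|^{m-1}$. As $\|\Phi_\zeta\|\geq1$ on $\mathbb T$, the integral in the lemma is at most $2\log N+n(h+\delta)/2$. ∎

*Proof of Theorem B.* By transposition we may take $p\le2$.

If $\operatorname{supp}f\subset B_n$, then $\|f^k\|_{\ell^1}\le|B_{nk}|^{1/2}\|f\|^k$. Riesz–Thorin interpolation gives $\|f^k\|_{p\to p}\le|B_{nk}|^{1/p-1/2}\|f\|^k$. This proves the upper bound.

For the lower bound, take $F_\zeta$ from Lemma 3.1. For each $g\in B_{nk}$, the coefficient $F_\zeta^k(g)$ is a nonzero integer polynomial. Jensen's formula gives $\int_{\mathbb T}\log|F_\zeta^k(g)|\ge0$. By the arithmetic–geometric mean inequality,
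$$\log\|F^k_\zeta\|_{\ell^p}\ge\frac1p\log|B_{nk}|+\frac1{|B_{nk}|}\sum_{g\in B_{nk}}\log|F_\zeta^k(g)|.$$
Thus $\int_{\mathbb T}\frac1k\log\|F_\zeta^k\|_{\ell^p}\ge nh/p$. The integrands are uniformly bounded above, and their upper limit is at most $\log r_p(F_\zeta)$. Fatou's lemma gives $\int_{\mathbb T}\log r_p(F_\zeta)\ge nh/p$. So for some $\zeta$,
$$r_p(F_\zeta)\ge e^{n(h/p-h/2-\delta)}\max(1,\|F_\zeta\|).\qquad∎$$

## 4. A version that is stable under real perturbations

In Sections 4–6 we assume $h>0$ and fix $q\in(1,2)$.

Given $n$, consider pairs $z=(f,\eta)$ with $\operatorname{supp}f\subset B_n$ and $\eta\in\mathbb C$. Put $\|z\|=\|f\|+|\eta|$ and $\mathcal B=\{\|z\|<1/2\}$. Call $z$ *real* if $f$ and $\eta$ are real. On $\Gamma\times\{1,2\}$ define
$$P(z)=\begin{pmatrix}f&\eta\\ \eta&f^{\mathsf T}\end{pmatrix},\qquad o=(e,1).$$
Then $\|P(z)\|\le\|z\|$. Call a map $E:\mathcal B\to\mathcal A_\kappa$ **$(\kappa,\epsilon)$-admissible** if it is holomorphic, has real entries at real $z$, and satisfies $[E(z)]_\kappa\le\epsilon$ on $\mathcal B$.

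**Proposition 4.1.** *There are $n$, $\kappa$ and $\epsilon\in(0,\frac14]$ with the following property. For every $(\kappa,\epsilon)$-admissible $E$ there is a real $z\in\mathcal B$ such that*
$$G_z:=(1-P(z)-E(z))^{-1}\delta_o$$
*is not $q$-summable on $\Gamma\times\{1\}$.*

*Proof.* Put $\beta=h(1/q-1/2)>0$. Choose $\delta>0$ small, and then $n$ large, so that Lemma 3.1 applies and
$$nh/q-(1+\delta)\big(n(h/2+\delta)+9\big)\ge\tfrac34n\beta.\tag{4.1}$$
Steps 2 and 3 impose finitely many conditions of the form "$\kappa$ large, $\epsilon$ small". None of them depends on $E$.

**Step 1: an analytic disc.** The function $\log(100(1+\|F_\zeta\|))$ on $\mathbb T$ is continuous and invariant under $\zeta\mapsto\bar\zeta$. Approximating it from above by a cosine polynomial, we get a real polynomial $\Lambda$ with
$$\operatorname{Re}\Lambda\ge\log\big(100(1+\|F_\zeta\|)\big)\ \text{ on }\mathbb T,\qquad 0<\Lambda(0)\le n(h/2+\delta)+7.$$
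Choose an integer $\nu\ge1$ such that every $F_\zeta(g)$ has degree at most $\delta\nu$, and put $\nu'=(1+\delta)\nu$. Define
$$z(\zeta)=e^{-\Lambda(\zeta)}\zeta^\nu\,(F_\zeta,1),\qquad P_\zeta=P(z(\zeta)).$$
By the maximum principle, $\|z(\zeta)\|\le1/100$ for $|\zeta|\le1$.

Draw an arc from $y$ to $x$ whenever $P_\zeta(x,y)\not\equiv0$. This happens when $x$ and $y$ lie in one sheet at distance at most $n$, or when they have the same $\Gamma$-coordinate. Such an entry is $e^{-\Lambda}$ times a polynomial with nonnegative integer coefficients. Its order of vanishing at $0$, denoted $j(x,y)$, lies in $[\nu,\nu']$.

Let $\ell(x)$ be the least total order of a path from $o$ to $x$. Write $|x,y|$ for the word distance between the $\Gamma$-coordinates. Then
$$\ell(x)-\ell(y)\le j(x,y)\ \text{ on arcs},\qquad \ell(x)-\ell(y)\le\nu'(|x,y|+1)\ \text{ for all }x,y.\tag{4.2}$$
Let $\Omega_k=B_{nk}\times\{1\}$. For $x\in\Omega_k$ we have $\ell(x)\le\nu'k$, so an optimal path to $x$ has at most $(1+\delta)k$ arcs. The functions
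$$v_k(\zeta)=\frac1k\log\big\|\zeta^{-\ell(\cdot)}G_{z(\zeta)}\big\|_{\ell^q(\Omega_k)}$$
are subharmonic near $\{0<|\zeta|\le1\}$.

**Step 2: a lower bound at one point.** Fix $\rho\in(0,1)$ with $e^{-\Lambda(\rho)}\ge\frac12e^{-\Lambda(0)}$. The matrix $P=P_\rho$ has nonnegative entries, and $E=E(z(\rho))$ is real. Matrix inequalities in this step are entrywise.

Let $c<1$ be the least nonzero entry of $P/4$. Any two points $x,y$ are joined by a path of $|x,y|+1$ arcs. So if $\epsilon\le c$ and $e^{-\kappa}\le c$, then
$$|E|\le\sum_{j\ge1}(P/4)^j.$$
Put $R=\sum_{j\ge0}(P/2)^j$. For $j\ge1$ we have $(P/2)^jR\le(P/2)R$. Hence $|E|R\le(P/2)R$. Since $E$ is real, it follows that $(P/2+E)R\ge0$. Therefore
$$(1-P-E)^{-1}=R\sum_{j\ge0}\big((P/2+E)R\big)^j\ge R,$$
where the series converges in operator norm.

Keeping one optimal path in $R(x,o)$ gives
$$G_{z(\rho)}(x)\ge\big(e^{-\Lambda(0)}/4\big)^{(1+\delta)k}\rho^{\ell(x)}\qquad(x\in\Omega_k).$$
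By (4.1),
$$v_k(\rho)\ge\tfrac34n\beta\quad\text{for all }k.\tag{4.3}$$

**Step 3: an upper bound on a small circle.** Choose $C_0\ge1$ with $|P_\zeta(x,y)|\le C_0|\zeta|^{j(x,y)}$ for all arcs and all $|\zeta|\le1$. Put
$$C=4C_0(|B_n|+1),\qquad C_1=\log(2C^{\nu'}).$$
Choose $\rho_0<\min(\rho,1/C)$ so small that $\theta=\log\rho/\log\rho_0$ satisfies $\theta C_1<n\beta/4$. Put $\tau=C\rho_0<1$.

Let $|\zeta|=\rho_0$, and consider the norm $\sum_x|u(x)|\tau^{-\ell(x)}$. By (4.2), $P_\zeta$ has operator norm at most $(|B_n|+1)C_0/C=1/4$ for this norm. So does $E(z(\zeta))$, provided $e^\kappa\ge\tau^{-\nu'}$ and $\epsilon\le\tau^{\nu'}/4$. The Neumann series gives $\sum_x|G_{z(\zeta)}(x)|\tau^{-\ell(x)}\le2$. Since $\ell\le\nu'k$ on $\Omega_k$,
$$v_k(\zeta)\le C_1\quad\text{for }|\zeta|=\rho_0.\tag{4.4}$$
We now fix $\kappa$ and $\epsilon$.

**Step 4: an upper bound on $\mathbb T$.** Suppose the conclusion fails for some admissible $E$. Put $u_k(z)=\frac1k\log\|G_z\|_{\ell^q(\Omega_k)}$. Then $\limsup u_k\le0$ at every real $z\in\mathcal B$. At every $z\in\mathcal B$ we have $\|G_z\|_{\ell^2}\le4$, so
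$$u_k(z)\le\tfrac1k\log\big(4|B_{nk}|^{1/q-1/2}\big)\longrightarrow n\beta .$$

Let $\|z\|\le1/100$. Its coefficientwise real and imaginary parts also have norm at most $1/100$. Apply (2.1) to $w\mapsto u_k(\operatorname{Re}z+w\operatorname{Im}z)$ on the upper half-disc of radius $10$, at the point $w=i$. The semicircle has harmonic measure $\frac4\pi\arctan\frac1{10}<\frac14$. Hence $\limsup u_k(z)\le n\beta/4$. In particular,
$$\limsup_k v_k\le n\beta/4\quad\text{on }\mathbb T.\tag{4.5}$$

Finally, apply (2.1) to $v_k$ on the annulus $\rho_0<|\zeta|<1$, at the point $\rho$. The inner circle has harmonic measure $\theta$. From (4.3)–(4.5) we get
$$\tfrac34n\beta\le\theta C_1+\tfrac14n\beta<\tfrac12n\beta,$$
a contradiction. ∎

## 5. Groups and graphs

### Failure of (b)

Apply Proposition 4.1 with $E=0$. Let $G_1,G_2$ be the restrictions of $G_z$ to the two sheets. They satisfy $(1-f)G_1-\eta G_2=\delta_e$ and $(1-f^{\mathsf T})G_2=\eta G_1$. Hence
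$$HG_1=(1-f^{\mathsf T})\delta_e,\qquad H:=(1-f^{\mathsf T})(1-f)-\eta^2.$$
The element $H$ is real, symmetric and finitely supported. On $\ell^2$ it satisfies $H\ge(1-\|f\|)^2-\eta^2>0$. Since $G_1\notin\ell^q$, it is $q$-singular. ∎

### Discrete Schrödinger operators

Define a graph $Y$ as follows. Its *principal* vertices form the set $\Gamma\times\{1,2\}$. For each $\gamma\in\Gamma$ and $g\in B_n$, add two *auxiliary* vertices $(\gamma,g,\pm)$, each joined to $(\gamma,2)$ and $(\gamma g,1)$. The graph $Y$ is connected, and $\Gamma$ acts on it freely with finite quotient. Let $A$ be its adjacency matrix and put $o'=(e,2)$.

For $z=(f,\eta)\in\mathcal B$ let $c_g=\delta_e(g)-f(g)$, so that $\operatorname{Re}(1+c_g)>\frac12$ and $|1+c_g|<\frac52$. Define a periodic diagonal matrix by
$$D(z)=\begin{cases}-1/(1+c_g)&\text{at }(\gamma,g,+),\\ 1&\text{at }(\gamma,g,-),\\ -\eta-\sum_{g\in B_n}c_g&\text{at principal vertices.}\end{cases}$$

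**Lemma 5.1.** *There is $\epsilon'>0$ with the following property. For every $(\kappa,\epsilon')$-admissible family $\tilde E$ of periodic matrices on $Y$, there is a real $z\in\mathcal B$ such that $T=D(z)-A+\tilde E(z)$ is invertible on $\ell^2(Y)$, has a negative diagonal entry, and satisfies $T^{-1}\delta_{o'}\notin\ell^q$.*

*Proof.* Take the Schur complement onto the principal vertices, first with $\tilde E=0$. Eliminating the pair $(\gamma,g,\pm)$ adds $(1+c_g)-1=c_g$ to all four entries indexed by $(\gamma,2)$ and $(\gamma g,1)$. The Schur complement is therefore
$$\begin{pmatrix}-\eta&1-f^{\mathsf T}\\1-f&-\eta\end{pmatrix}=J(1-P(z)),\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$

The auxiliary block of $D(z)-A$ is diagonal, with inverse bounded uniformly in $z$. So for small $\epsilon'$ it remains invertible in $\mathcal A_\kappa$ after adding $\tilde E$. The Schur complement then becomes $J(1-P(z)-E(z))$, where $E$ is $(\kappa,\epsilon)$-admissible.

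Take $z$ from Proposition 4.1. Then $T$ is invertible, and $T^{-1}\delta_{o'}$ equals $G_z$ on the principal vertices. The diagonal entry at $(\gamma,g,+)$ is at most $-\frac25+\epsilon'<0$. ∎

### Failure of (c)

Take $T=D-A$ from Lemma 5.1 with $\tilde E=0$. Give each edge of $Y$ length $\pi/2$. At each vertex $v$, attach a pendant edge of length $l_v\in(\pi/2,3\pi/2)$ with $\tan l_v=-D_v$. This is a $\Gamma$-periodic metric graph. The form of $-\Delta-1$ on it is $\mathcal Q(u)=\int(|u'|^2-|u|^2)$, with domain the continuous $H^1$ functions.

For $\xi\in\ell^2(Y)$, define a function $\hat\xi$ as follows. On the edge $vw$ it is $\xi_v\cos s+\xi_w\sin s$. On the pendant edge at $v$ it is $\xi_v\cos(l_v-s)/\cos l_v$. Here $s$ is the distance from $v$.

The form domain is the topological direct sum of $\{\hat\xi\}$ and the space $\mathcal H_0$ of functions vanishing at the vertices of $Y$. Integration by parts shows that the two summands are $\mathcal Q$-orthogonal and that
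$$\mathcal Q(\hat\xi)=\langle T\xi,\xi\rangle.$$
On $\mathcal H_0$ the form decouples into interval problems of finitely many types. None has eigenvalue $1$, since $\sin(\pi/2)\ne0$ and $\cos l_v\neq0$. Both blocks are invertible, so $1\notin\sigma_2(-\Delta)$.

Choose a smooth $\varphi$, supported inside the pendant edge at $o'$, with $\int\varphi\,\hat\xi=\xi_{o'}$ for all $\xi$. On the edges of $Y$, the function $(-\Delta-1)^{-1}\varphi$ equals $\hat\xi$ with $\xi=T^{-1}\delta_{o'}\notin\ell^q$. So it is not in $L^q$, and $-\Delta$ is $q$-singular. ∎

## 6. Manifolds

### Failure of (d)

We construct smooth differential operators whose effective matrices are admissible perturbations of $D(z)-A$.

**Step 1: balls and tubes.** Map the vertices of $Y$ equivariantly and injectively into $X$, and join adjacent vertices equivariantly by arcs. Since $d\ge3$, general position in $M$ makes this an embedding, with arcs that are radial near their ends.

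Choose equivariantly small open balls $U_v$ around the vertices. Then choose thin open tubes $W_{vw}$ around the parts of the arcs outside these balls. We can arrange the following.

- The balls have pairwise disjoint closures, and so do the tubes.
- $W_{vw}$ meets $U_v$ and $U_w$, and its closure meets no other closed ball.
- Both $W_{vw}$ and $W'_{vw}=W_{vw}\setminus(\overline U_v\cup\overline U_w)$ are connected.

Choose equivariant smooth nonnegative functions $\alpha_v,\beta_{vw},\chi_v$ such that
$$\{\alpha_v>0\}=U_v,\qquad\{\beta_{vw}>0\}=W_{vw},\qquad\chi_v\in C_c^\infty(U_v),\quad\textstyle\int\chi_v=1.$$
Put $(\Pi u)_v=\int\chi_vu$.

As before, $|v,w|$ is the word distance between $\Gamma$-coordinates. The balls are uniformly separated and $X$ is quasi-isometric to $\Gamma$. So $|v,w|\le C_*\operatorname{dist}(U_v,U_w)$ for some $C_*$. Set
$$\mu=\kappa+h+1,\qquad m=2\mu C_*.$$

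**Step 2: each tube couples its ends.** For real $\xi_1,\xi_2$ let
$$S_{vw}(\xi_1,\xi_2)=\inf\int\beta_{vw}\big(|\nabla u|^2+m^2u^2\big).$$
The infimum is over real $u\in H^1(X)$ equal to $\xi_1$ on $U_v$ and to $\xi_2$ on $U_w$. This is a nonnegative quadratic form. We claim that $S_{vw}(1,1)<S_{vw}(1,-1)$.

Let $u_j$ be a minimizing sequence for $(1,-1)$. Then $|u_j|$ is a competitor for $(1,1)$ with the same energy. If the claim fails, $|u_j|$ is also minimizing. By the parallelogram law, both sequences converge in $H^1_{\rm loc}(W_{vw})$, to $u$ and $|u|$. Both limits solve $\operatorname{div}(\beta_{vw}\nabla u)=m^2\beta_{vw}u$ in $W'_{vw}$.

Thus $u^+$ and $u^-$ are nonnegative solutions in $W'_{vw}$ with $u^+u^-=0$. By the strong maximum principle, one of them vanishes there. That function lies in $H^1_{\rm loc}(W_{vw})$ and takes only the values $0$ and $1$, each on a set of positive measure. This contradicts the connectedness of $W_{vw}$ and proves the claim.

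Rescale each $\beta_{vw}$ so that the cross term of $S_{vw}$ is $-2\xi_1\xi_2$. Summing over edges,
$$\|\xi\|^2+\sum_{vw}S_{vw}(\xi_v,\xi_w)=\langle S\xi,\xi\rangle,\qquad S=D_0-A\ge1,$$
where $D_0$ is real, diagonal and periodic.

**Step 3: a high-contrast limit.** For $s,t\ge0$ put
$$a_0=s+\sum\beta_{vw},\qquad a=a_0+t\sum\alpha_v,$$
$$\mathcal Q_{s,t}(u)=\int\big(a|\nabla u|^2+m^2a_0|u|^2\big)+\|\Pi u\|^2.$$
For $s>0$ this form defines an isomorphism $Q_{s,t}:H^1\to H^{-1}$. Let $K_{s,t}=\Pi Q_{s,t}^{-1}\Pi^*$. We claim that
$$\lim_{s\to0}\lim_{t\to\infty}K_{s,t}=S^{-1}\quad\text{entrywise.}\tag{6.1}$$

For real $\xi\in\ell^2(Y)$,
$$\langle K_{s,t}\xi,\xi\rangle=\sup_{u\text{ real}}\big\{2\langle\xi,\Pi u\rangle-\mathcal Q_{s,t}(u)\big\}.$$
The maximizers satisfy $\mathcal Q_{s,t}(u)\le\|\xi\|^2$. As $t\to\infty$ they stay bounded in $H^1$, and their weak limits lie in the space $\mathcal H_c$ of functions constant on each $U_v$. By weak lower semicontinuity, the supremum tends to the supremum over $\mathcal H_c$ with $\mathcal Q_{s,0}$ in place of $\mathcal Q_{s,t}$. As $s\downarrow0$, this increases to
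$$\sup_{u\in\mathcal H_c}\big\{2\langle\xi,\Pi u\rangle-\mathcal Q_{0,0}(u)\big\}.\tag{6.2}$$

On $\mathcal H_c$ we have $\mathcal Q_{0,0}(u)\ge\langle S\Pi u,\Pi u\rangle$. This is sharp for every finitely supported value $\xi'$ of $\Pi u$. To see this, start with a compactly supported $u_0\in\mathcal H_c$ with $\Pi u_0=\xi'$. For each tube meeting its support, add $\vartheta_{vw}(u_{vw}-u_0)$. Here $u_{vw}$ nearly attains $S_{vw}(\xi'_v,\xi'_w)$, and the cutoff $\vartheta_{vw}$ equals $1$ on $W_{vw}$ and vanishes on all other tubes and on all balls except $U_v,U_w$.

Hence (6.2) equals $\sup_{\xi'}\{2\langle\xi,\xi'\rangle-\langle S\xi',\xi'\rangle\}=\langle S^{-1}\xi,\xi\rangle$. Polarization gives (6.1).

**Step 4: the operators.** For $z\in\mathcal B$, put $\tau_v(z)=1+(D(z)-D_0)_v$ and
$$\mathcal L_z=-\operatorname{div}(a\nabla)+b_z,\qquad b_z=m^2a_0+\sum_v\tau_v(z)\chi_v.$$
The coefficients are smooth and periodic. We can write
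$$\mathcal L_z=Q_z+\Pi^*(D(z)-D_0)\Pi,\tag{6.3}$$
where $Q_z$ is the operator of the form
$$\mathcal Q_z(u)=\mathcal Q_{s,t}(u)+\sum_v\tau_v(z)\int\chi_v|u-(\Pi u)_v|^2 .$$

The $\tau_v$ are bounded on $\mathcal B$. Poincaré's inequality gives $\int\chi_v|u-(\Pi u)_v|^2\le C\int\alpha_v|\nabla u|^2$. So on the Hilbert space $(H^1,\mathcal Q_{s,t})$, the sesquilinear form $\mathcal Q_z-\mathcal Q_{s,t}$ has norm at most $C_2/t$, with $C_2$ independent of $s,t,z$. On the same space, $\Pi$ has norm at most $1$.

Take $t\ge4C_2$. Then $Q_z$ is invertible. The periodic matrix $K(z)=\Pi Q_z^{-1}\Pi^*$ is holomorphic in $z$, is real for real $z$, and satisfies
$$\|K(z)-K_{s,t}\|\le2C_2/t.\tag{6.4}$$

**Step 5: uniform decay.** We use an Agmon-type estimate. Fix a vertex $w$ and $R>0$. By Lipschitz extension, there is a bounded real function $\phi$ with $|\nabla\phi|\le C_*$ that equals $\min(|v,w|,R)$ on each $U_v$. Because $\phi$ is constant on each ball,
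$$\operatorname{Re}\mathcal Q_z(e^{-\mu\phi}u,e^{\mu\phi}u)=\operatorname{Re}\mathcal Q_z(u)-\mu^2\!\int a_0|\nabla\phi|^2|u|^2\ge\Big(\frac34-\frac14\Big)\mathcal Q_{s,t}(u)\ge\frac12\|\Pi u\|^2.$$
For $u=e^{\mu\phi}Q_z^{-1}\Pi^*\delta_w$, the left side equals $\operatorname{Re}(\Pi u)_w$. Hence $\|\Pi u\|\le2$. Letting $R\to\infty$ gives
$$|K(z)(v,w)|\le2e^{-\mu|v,w|},\tag{6.5}$$
uniformly in $s,t,z$.

**Step 6: conclusion.** We have $\sum_\gamma e^{(\kappa-\mu)|\gamma|}<\infty$. So (6.1), (6.4) and (6.5) show that $S^{-1}\in\mathcal A_\kappa$, that $K$ is holomorphic with values in $\mathcal A_\kappa$, and that
$$\lim_{s\to0}\limsup_{t\to\infty}\ \sup_{z\in\mathcal B}\,[K(z)-S^{-1}]_\kappa=0.$$
Inversion in $\mathcal A_\kappa$ is continuous and holomorphic near $S^{-1}$. We can therefore fix $s,t$ so that $\tilde E(z)=K(z)^{-1}-S$ is $(\kappa,\epsilon')$-admissible. Take the real $z$ given by Lemma 5.1. Then
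$$T=D(z)-A+\tilde E(z)=K(z)^{-1}+D(z)-D_0$$
is invertible, and so is $TK(z)=1+(D(z)-D_0)K(z)$.

Recall that $1+B_1B_2$ is invertible if and only if $1+B_2B_1$ is. By (6.3), $\mathcal L_z:H^1\to H^{-1}$ is therefore invertible. If $\mathcal L_zu=\Pi^*\xi$, then $\Pi u=K(z)\big(\xi-(D(z)-D_0)\Pi u\big)$. This means
$$\Pi\mathcal L_z^{-1}\Pi^*=T^{-1}.$$
Since $\Pi$ maps $L^q$ to $\ell^q$, we conclude that $\mathcal L_z^{-1}\chi_{o'}\notin L^q$. Also, $\mathcal L_z$ is not a nonnegative operator, because $T$ is not.

Finally, put
$$H=a^{-1/2}\mathcal L_za^{-1/2}=-\Delta+V,\qquad V=\frac{b_z}a+\frac{\Delta\sqrt a}{\sqrt a}\in C^\infty(M,\mathbb R).$$
Then $H$ is invertible on $L^2(X)$, and $H^{-1}$ maps some test function outside $L^q$. So $H$ is $q$-singular. ∎

### Failure of (e)

Let $\lambda_1$ be the lowest eigenvalue of this operator $H$ on $M$, with eigenfunction $\psi_1>0$. The ground state transform by the lift of $\psi_1$ gives $H\ge\lambda_1$ on $L^2(X)$. Since $H$ is not nonnegative there, $\lambda_1<0$.

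Consider on $M$ the equation
$$H\psi+\psi^{(d+2)/(d-2)}=0.$$
A small multiple of $\psi_1$ is a subsolution, and a large constant is a supersolution. As in the negative case of the Yamabe problem, the method of sub- and supersolutions gives a smooth solution $\psi>0$.

Put $\mathsf g'=\psi^{4/(d-2)}\mathsf g$. Then $\Delta_{\mathsf g'}u=\psi^{-2d/(d-2)}\operatorname{div}(\psi^2\nabla u)$, and hence
$$H(\psi u)=\psi^{(d+2)/(d-2)}\,(-\Delta_{\mathsf g'}-1)u .$$
On $X$, the function $\psi$ and its reciprocal are bounded with all their derivatives. So $-\Delta_{\mathsf g'}-1$ is invertible on $L^2(X)$, and its inverse maps some test function outside $L^q$. Thus $-\Delta_{\mathsf g'}$ is $q$-singular. With Lemma 2.1, this completes the proof of Theorem A. ∎

## 7. Proof of Theorem C

Assume that $X$ does not have uniformly subexponential growth, and fix $q\in(1,2)$. Balls of any fixed radius have volume bounded above and below, and satisfy a uniform Poincaré inequality.

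**Step 1: local weights.** Let $k_x=(1-\Delta)^{-1}\mathbf 1_{B(x,1)}$. Then $0<k_x\le1$ and $\int k_x\le C$. Moreover, uniformly in $x$,
$$k_x\ge c>0\ \text{ on }B(x,4),\qquad|\nabla k_x|+|\Delta k_x|\le Ck_x.\tag{7.1}$$
The bound on $\Delta k_x=k_x-\mathbf 1_{B(x,1)}$ follows from the lower bound. On manifolds, the other two bounds follow from the standard local heat kernel lower bound, Harnack's inequality and interior gradient estimates.

On a metric graph, $u=k_x$ satisfies $u>0$ and $u''\le u$. Along an edge leaving a vertex, $0<u(s)\le u(0)\cosh s+u'(0)\sinh s$. So every outgoing derivative satisfies $u'(0)\ge-Cu(0)$. The Kirchhoff condition then gives $u'(0)\le Cu(0)$. The inequality $(u'/u)'\le1-(u'/u)^2$ propagates this upper bound along each edge, in both directions. Hence $|u'|\le Cu$. Testing the equation against $(1-\operatorname{dist}(x,\cdot))_+$ gives $u(x)\ge c$, and (7.1) follows.

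**Step 2: a Hardy inequality along chains.** Let $f$ be real, Lipschitz and compactly supported. Write $f_x$ for its mean on $B(x,1)$, and put $\mathcal E_x=\int|\nabla f|^2k_x$. We have
$$\int f^2k_x=\int_{B(x,1)}f^2-2\int f\,\nabla f\cdot\nabla k_x .$$
Together with (7.1), Cauchy–Schwarz and Poincaré's inequality, this gives
$$\int f^2k_x\le C(f_x^2+\mathcal E_x),\qquad|f_x-f_{x'}|^2\le C\mathcal E_x\ \text{ if }\operatorname{dist}(x,x')\le1 .$$

Fix $\eta>0$, and let $x_0,\dots,x_r$ be a chain with steps of length at most $1$. The numbers $y_j=e^{-\eta j/2}|f_{x_j}|$ satisfy
$$y_{j+1}\le e^{-\eta/2}y_j+C(e^{-\eta j}\mathcal E_{x_j})^{1/2}.$$
Take $\ell^2$ norms in $j$. We find that the *chain weight* $w_*=\sum_je^{-\eta j}k_{x_j}$ satisfies
$$\int f^2w_*\le C_\eta\Big(\int|\nabla f|^2w_*+\int_{B(x_0,1)}f^2\Big),\tag{7.2}$$
with $C_\eta$ independent of the chain.

**Step 3: the potential.** By assumption there are $a>0$, integers $r_n\ge n$, points $o_n$, and $2$-separated sets $Z_n\subset B(o_n,r_n)$ with $|Z_n|\ge e^{ar_n}$. Choose $\eta>0$ with $\eta q/2<a(1-q/2)$.

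For $y\in Z_n$, let $w_{n,y}$ be the weight of a chain of $r_n$ steps from $o_n$ to $y$. Put
$$w=\sum_n\frac{1}{n^4|Z_n|}\sum_{y\in Z_n}w_{n,y},\qquad b=\sum_nn^{-4}\mathbf 1_{B(o_n,1)},\qquad\psi=\sqrt w .$$
By Step 1, $w\in L^1\cap L^\infty$ and $b+|\nabla w|+|\Delta w|\le Cw$. On a metric graph, $w$ and $\psi$ satisfy the Kirchhoff conditions. Hence
$$V=\Delta\psi/\psi+b/w$$
is bounded, and $\psi$ lies in the $L^2$ domain of $H=-\Delta+V$.

The form of $H$ at $\psi f$ equals $\int(|\nabla f|^2w+bf^2)$. Summing (7.2) shows that this is at least $c\|\psi f\|_2^2$. So $0\notin\sigma_2(H)$. Next,
$$0\le H\psi=b/\psi\le C\sqrt b\le C\sum_nn^{-2}\mathbf 1_{B(o_n,1)}\in L^1\cap L^2 .$$
On each of the disjoint balls $B(y,1)$, $y\in Z_n$, we have $w\ge cn^{-4}|Z_n|^{-1}e^{-\eta r_n}$. Therefore
$$\int\psi^q\ge c\,n^{-2q}|Z_n|^{1-q/2}e^{-\eta qr_n/2}\longrightarrow\infty .$$
So $\psi\notin L^q$ and $H$ is $q$-singular. Lemma 2.1 finishes the proof. ∎

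## 8. Scope

The theorems characterize growth by a class of operators. They do not claim that every operator on a space of exponential growth has $p$-dependent spectrum. For each $q<2$, our examples have non-real spectrum for all $p\notin[q,q']$ simultaneously.

Three questions remain open here: whether one operator can serve for all $p\ne2$, whether the element in (b) can be chosen to be a probability measure, and whether the equivalence with (d) and (e) extends to all normal covers of surfaces.
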